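\documentclass[10pt]{article}
\usepackage[a4paper, total={6in, 8in}]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\Ex{\mathbb{E}}
\def\Pb{\mathbb{P}}
\def\En{\mathsf{H}}
\def\D{\mathcal{D}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{The sum-product problem for one set and for two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every finite $A\subset\C$ satisfies
\[
\max(|A+A|,|AA|)\geq |A|^{\frac{68}{49}-o(1)}\,.
\]
Here $68/49=1.3877\ldots$, while the best exponent in the literature over the reals is $1.3387\ldots$. We also pass the exponent $4/3$ for two unrelated sets: if $A,B\subset \C$ have the same size, then
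\[
\max(|A+B|,|AB|)\geq |A|^{\frac{19}{14}-o(1)}\,.
\]
Both bounds come from a theorem on how the differences of a set are distributed among the cosets of a multiplicative group of small rank.
\end{abstract}

\section{Introduction}\label{sec:intro}
For finite sets $A,B$ of complex numbers, write
\[
A+B=\{a+b\colon a\in A,\,b\in B\},\qquad AB=\{ab\colon a\in A,\,b\in B\}\,.
\]
The sum-product problem begins with a conjecture of Erd\H os and Szemer\'edi \cite{ES}.

\begin{conjecture}
Every finite $A\subset\Z$ satisfies $\max(|A+A|,|AA|)\geq |A|^{2-o(1)}$.
\end{conjecture}

Over the reals, Elekes \cite{Elekes} obtained the exponent $5/4$ and Solymosi \cite{Solymosi} the exponent $4/3$. Konyagin and Shkredov \cite{KS} were the first to exceed $4/3$. After further work, including that of Shakan \cite{Shakan}, Rudnev and Stevens \cite{RS} reached $\frac43+\frac2{1167}$. This was raised to $\frac43+\frac2{951}$ by Bloom \cite{Bloom}, to $\frac43+\frac{10}{4407}$ by Cushman \cite{Cushman}, to $\frac{135}{101}$ by Zhang, Wang and Zeng \cite{ZWZ}, and to $1.338794$ by Jia and Shen \cite{JS}. In the other direction, Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} showed that the true exponent over $\R$ is less than $2$, and it is now known to be less than $1.8978$ \cite{JS}. Our first result is the following.

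\begin{theorem}\label{t:one}
Every finite $A\subset\C$ satisfies $|A+A|^{21}|AA|^{28}\geq |A|^{68-o(1)}$. In particular,
\[
\max(|A+A|,|AA|)\geq |A|^{\frac43+\frac{8}{147}-o(1)}\,.
\]
\end{theorem}

Elekes's argument applies equally to $A+B$ and $AB$ for two different sets. Solymosi's argument, on which the later bounds depend, needs $A+A$ and $B+B$ instead of $A+B$, and $5/4$ is the best exponent for two sets that we know of in the literature. Our second result removes the hypothesis $A=B$ from the theorem of Rudnev and Stevens. Its exponent $19/14=1.3571\ldots$ is still larger than all the one-set exponents in the history above.

\begin{theorem}\label{t:two}
If $A,B\subset \C$ are finite and $|A|=|B|$, then
\[
\max(|A+B|,|AB|)\geq |A|^{\frac43+\frac1{42}-o(1)}\,.
\]
\end{theorem}

The natural target for our method is $|A+A||AA|\geq|A|^{3-o(1)}$, which would give the exponent $3/2$. We do not reach it. The obstacle is described at the end of Section~\ref{sec:one}.

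\subsubsection*{Organisation of paper}
The rest of this section outlines the proofs and states the main tool, Theorem~\ref{t:cosets}. Section~\ref{sec:prelim} moves the problem to a number field and finds a suitable group of small rank. Section~\ref{sec:prop} proves two energy estimates, and Section~\ref{sec:one} deduces Theorem~\ref{t:one}. Section~\ref{sec:cosets} proves Theorem~\ref{t:cosets} and can be read on its own. Theorem~\ref{t:two} is proved in Section~\ref{sec:two}.

Apart from textbook facts, we quote two results: a theorem of Cohen and Zakharov (Lemma~\ref{l:cz}) and, for Theorem~\ref{t:two} only, the complex Szemer\'edi--Trotter theorem.

\subsubsection*{Notation}
The sets in Theorems \ref{t:one} and \ref{t:two} have $n$ elements, with $n$ large. We put
\begin{equation}\label{e:par}
\ell=\log n,\qquad k=\exp(\ell^{9/10}),\qquad \theta=\ell^{-10}\,.
\end{equation}
The symbols $\ll,\gg$ and $O(\cdot)$ hide absolute constants, and $\lesssim,\gtrsim$ hide factors $n^{o(1)}$. Shannon entropy is denoted by $\En$. The rank of a finitely generated abelian group is its torsion-free rank.

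\subsection{Outline of the proofs of Theorems \ref{t:one} and \ref{t:two}}
Let $S=A+A$. We first find a multiplicative group $\Gamma$, of rank about $\log n$, which accounts for essentially all coincidences among typical products. For this outline, suppose that $A\subset\Gamma$. The link between $\Gamma$ and addition is the following statement.

\begin{theorem}\label{t:cosets}
Let $\ell$ be sufficiently large, and define $k,\theta$ by \eqref{e:par}. Let $X$ be a finite subset of a number field $F$, and let $\Gamma\leq F^*$ be a finitely generated group of rank at most $\ell^{11/10}$ containing $-1$. Give the edge $xy$ of the complete graph on $X$ the colour $(x-y)\Gamma$. Then one can delete at most $\theta|X|^2$ edges and orient the others so that at most $k$ edges of any one colour leave any one vertex.
\end{theorem}

Thus for $X\subseteq A$ the sums $x+y$ are spread over at least about $|X|$ cosets of $\Gamma$. If $y/x$ has $m$ representations in $A/A$, then the coset of $x+y$ contains at least $m$ elements of $S$. Hence $m\lesssim|S|/|X|$ for almost all pairs from $X$.

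Suitable choices of $X$ bound the third multiplicative energy of $A$ by $|S|n^2$, and the number of solutions of $x_1x_2x_3=x_1'x_2'x_3'$ by $|S|n^3$. Cushman, Demeter and Wu \cite{CDW} used the additive analogues of these two bounds for convex sets, within the scheme of Schoen and Shkredov \cite{SS} and Rudnev and Stevens \cite{RS}. Here, through the Katz--Koester inclusion \cite{KK}, the second bound shows that $AA_\lambda$ is small for a popular ratio $\lambda$, where $A_\lambda=A\cap\lambda^{-1}A$.

We play this against an idea of Konyagin and Shkredov \cite{KS}, in the form given to it in \cite{RS}: the sets $A_\lambda$ have additive structure, so $AA_\lambda$ should be large. Counting in cosets shows that almost all sums from $A_\lambda$ lie in a small set. Theorem~\ref{t:cosets}, applied to a set of slopes, then allows us to run Solymosi's vector-sum argument with only this almost-all information.

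For two sets we have no such bound for the six-variable equation. We replace it by an entropy estimate which uses only sums $a+b$.

\subsection{Outline of the proof of Theorem \ref{t:cosets}}
Suppose that a dense set of edges lies in monochromatic subgraphs of large minimum degree. Take a random edge $xy$ and a second edge $xy'$ of the same colour. We compare $|x-y|_v$ with $|y-y'|_v$ at every place $v$ of $F$. Where $\Gamma$ consists of units, the ultrametric inequality gives $|y-y'|_v\leq|x-y|_v$. Elsewhere the same holds on average, by Cauchy--Schwarz. The product formula forces near equality. So every large set of neighbours of $x$ in one colour is distributed like the whole of $X$. On the other hand, the small rank of $\Gamma$ lets us split such a set into large parts with visibly different distributions.

The underlying mechanism is that of Mumford's gap principle \cite{Mumford}. We take from OpenAI's proof of the weak pinned distance theorem \cite{Pinned} the use of an extremal graph, the random nested grids at the infinite places, and the conversion of the product formula into a variance estimate. Such grids are also used in connection with multiplicative rank in \cite{Dot}.

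\section{Preliminaries}\label{sec:prelim}
We start from the entropic theorem of Cohen and Zakharov \cite{CZ}, which builds on \cite{GGMT}. Write $\pi_V$ for the quotient map by $V$.

\begin{lemma}\label{l:cz}
For every $\eps>0$ there is $C_0(\eps)$ such that, for any independent random variables $X,Y$ in $\mathbb F_2^D$, there is a subspace $V$ of dimension at most $C_0(\eps)(\En(X)+\En(Y))$ with
\[
\En(\pi_VX)+\En(\pi_VY)-\En(\pi_VX+\pi_VY)\leq\eps(\En(X)+\En(Y))\,.
\]
\end{lemma}

The left side equals $\En(\pi_VX\mid\pi_V(X+Y))$. We need a version in $\Z^D$. The first half of its proof is a local-to-global step of the kind used in \cite{CZ}, and the second adapts the descent modulo $2$ from \cite{GMT}.

\begin{lemma}\label{l:rank}
For every $\eps>0$ there is $C=C(\eps)$ such that, for any independent finitely supported random variables $X,Y$ in $\Z^D$, there is a subgroup $G$ of rank at most $C(\En(X)+\En(Y))$ with
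\[
\En(\pi_GX\mid X+Y)\leq\eps(\En(X)+\En(Y))\,.
\]
\end{lemma}

\begin{proof}
Put $J=\lceil3/\eps\rceil$, $C_0=C_0(\eps/3)$ and $C=3JC_0/\eps$. First let $(X,U)$ be independent of $(Y,W)$, with $X,Y$ in a finite vector space over $\mathbb F_2$. Set $h(V)=\En(\pi_VX\mid U)+\En(\pi_VY\mid W)$. We claim that some $V$ satisfies
\begin{equation}\label{e:cond}
\dim V\leq Ch(0),\qquad \En(\pi_VX\mid\pi_V(X+Y),U,W)\leq\eps h(V)\,.
\end{equation}
Choose $V$ to minimise $h(V)+\dim V/C$. This gives the first inequality. After passing to the quotient, we may assume that $V=0$ and that $h-h(V')\leq\dim V'/C$ for all $V'$, where $h=h(0)$.

Apply Lemma~\ref{l:cz}, with $\eps/3$, conditionally on $U=u$ and $W=w$, and call the resulting subspace $V_{u,w}$. Let $W_1,\dots,W_J$ be fresh independent copies of $W$, and let $V_j=\sum_{i\leq j}V_{U,W_i}$. The numbers $\En(\pi_{V_j}X\mid U,W_1,\dots,W_j)$ decrease with $j$ and lie in $[0,h]$. Fix $j<J$ for which the next decrease is at most $h/J$. Since $W$ can play the part of $W_{j+1}$, with $Z=(U,W,W_1,\dots,W_j)$ we have $\En(\pi_{V_j}X\mid\pi_{V_{U,W}}X,Z)\leq h/J$. Therefore
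\[
\En(X\mid X+Y,Z)\leq\frac{\eps h}3+\frac hJ+\En(X\mid X+Y,\pi_{V_j}X,Z)\leq \frac{2\eps h}3+\En(Y\mid\pi_{V_j}Y,Z)\,.
\]
As $V_j$ is independent of $(Y,W)$, the last term is at most $\Ex\dim V_j/C\leq JC_0h/C=\eps h/3$. This proves \eqref{e:cond}.

Now let $X,Y$ lie in $\Z^D$, let $U,W$ be functions of $X,Y$ respectively, and put $h=\En(X\mid U)+\En(Y\mid W)$. We find $G$ of rank at most $Ch$ with $\En(\pi_GX\mid X+Y,U,W)\leq\eps h$, by downward induction on the total number of values of $U$ and $W$. The lemma is the case of constant $U,W$.

Choose base points $x_u,y_w$ in the fibres of $U,W$. Let $G_0$ be generated by the values of $X-x_U$ and $Y-y_W$, and apply \eqref{e:cond} to the images of these variables in $G_0/2G_0$. If $h(V)=0$, then $V=G_0/2G_0$, so $G_0$ has rank at most $Ch$ and we take $G=G_0$. Otherwise, append $\pi_V(X-x_U)$ to $U$ and $\pi_V(Y-y_W)$ to $W$. This lowers $h$ by $h(V)$, and the appended information has entropy at most $\eps h(V)$ given $X+Y,U,W$. The inductive hypothesis completes the proof.
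\end{proof}

Given a multiplicative group $\Gamma$, call $[a,b]=(ab,a\Gamma)$ a \emph{labelled product}. It also determines $b\Gamma$. We have $[a,b]=[a',b']$ exactly when $(a',b')=(ta,b/t)$ for some $t\in\Gamma$.

\begin{lemma}\label{l:reg}
Let $A_0,B_0\subset\C$ have $n$ elements each, and put $P=|A_0B_0|$. There are $F$ and $\Gamma$ as in Theorem~\ref{t:cosets}, sets $A,B\subset F^*$ with $n\lesssim|A|,|B|\leq n$, and a set $\Pi$ of labelled products, such that:
\begin{enumerate}
\item[(i)] the set $S=A+B$ omits $0$, and $|S|\leq|A_0+B_0|$;
\item[(ii)] $|\Pi|\lesssim P$, and each element of $\Pi$ equals $[a,b]$ for $\gtrsim n^2/P$ pairs in $A\times B$;
\item[(iii)] each $a\in A$ has $[a,b]\in\Pi$ for at least $3/4$ of all $b\in B$, and vice versa;
\item[(iv)] $A$ meets $\Delta$ cosets of $\Gamma$, in at most $L$ points each, where $\Delta L\lesssim n$.
\end{enumerate}
If $A_0=B_0$, we may take $A=B$.
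\end{lemma}

\begin{proof}
Discard $0$. Consider the $\Q$-algebra generated by the remaining elements, their inverses, and the inverses of their nonzero differences. By the Nullstellensatz it has a homomorphism to a number field $F$. This is injective on our sets and enlarges neither the sumset nor the product set. Keeping a random member of each pair $\{x,-x\}$, we obtain subsets of size at least $n/3$ with no zero sum.

Let $\eps\geq1/\ell$ tend to zero so slowly that $2C(\eps^4)\leq\ell^{1/10}$. Apply Lemma~\ref{l:rank}, with $\eps^4$, to uniformly random elements $a,b$ of the two sets, in the multiplicative group generated by the sets and $-1$, modulo torsion. We obtain $\Gamma\ni-1$ of rank at most $\ell^{11/10}$ with $\En(a\Gamma\mid ab)\leq2\eps^4\ell$. By Markov's inequality, outside an event of probability $2\eps^3$, the coset $a\Gamma$ has conditional probability at least $n^{-\eps}$ given $ab$. The labelled products with this property form a set $\Pi_1$ of size at most $n^\eps P$.

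In each set, group the cosets by the number of elements they contain, up to a factor $n^\eps$, and keep the group with the most elements. This gives subsets $A_1,B_1$ of size $\gg\eps n$ for which (iv) holds. All but a proportion $O(\eps)$ of the pairs in $A_1\times B_1$ have $[a,b]\in\Pi_1$.

Starting from $\Pi=\Pi_1$, repeat the following while possible. Remove from $\Pi$ an element with fewer than $\eps|A_1||B_1|/|\Pi_1|$ surviving representations. Remove an element $a$ for which more than $|B_1|/8$ surviving $b$ have $[a,b]\notin\Pi$, and likewise with the sets exchanged. If $A_0=B_0$, make every choice and removal in both sets at once. Only $O(\eps)|A_1||B_1|$ pairs ever have $[a,b]\notin\Pi$ while both members survive. So only a proportion $O(\eps)$ of each set is removed, and the final sets are as required.
\end{proof}

We keep the notation of Lemma~\ref{l:reg} except in Section~\ref{sec:cosets}. For $t\in\Gamma$, $a\in A$ and $b\in B$, put
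\[
A_t=A\cap t^{-1}A,\qquad r_A(t)=|A_t|=r_A(1/t),\qquad m(a,b)=|\{t\in\Gamma\colon ta\in A,\ tb\in B\}|\,,
\]
and use the first two notations for other sets too. By (ii), (iii) and Cauchy--Schwarz,
\begin{equation}\label{e:energy}
E:=\sum_{t\in\Gamma}r_A(t)r_B(t)\gtrsim n^4/P\,.
\end{equation}
Call $z\in S$ \emph{$\rho$-poor} if $|S\cap z\Gamma|\leq k|S|/(\theta\rho)$. Since $m(a,b)\leq|S\cap(a+b)\Gamma|$, we have $m(a,b)\lesssim|S|/\rho$ whenever $a+b$ is $\rho$-poor.

\begin{lemma}\label{l:poor}
If $X\subseteq A$ and $Y\subseteq B$ have at least $\rho$ elements each, then $x+y$ is $\rho$-poor for all but $6\theta|X||Y|$ pairs in $X\times Y$. Moreover,
\begin{equation}\label{e:third}
\sum_{t\in\Gamma}r_A(t)r_B(t)\min(r_A(t),r_B(t))\lesssim|S|n^2\,.
\end{equation}
\end{lemma}

\begin{proof}
Rounding $\rho$ up and averaging over subsets, we may assume that $|X|=|Y|=\rho$. Apply Theorem~\ref{t:cosets} to the disjoint union $X\cup(-Y)$. At most $4\theta\rho^2$ edges are deleted, and each colour keeps at most $2\rho k$ edges. The sums which are not $\rho$-poor occupy at most $\theta\rho/k$ cosets. This proves the first claim.

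Now consider those $t$ for which the minimum in \eqref{e:third} lies in $[\rho,2\rho)$. At least half of the pairs in $A_t\times B_t$ have $m(a,b)\lesssim|S|/\rho$, and each pair occurs for at most $m(a,b)$ values of $t$. So the sum of $r_A(t)r_B(t)$ over these $t$ is $\lesssim n^2|S|/\rho$. Sum over dyadic $\rho$.
\end{proof}

\section{Propositions \ref{p:six} and \ref{p:moment}}\label{sec:prop}
In this section and the next, $A=B$ and $r=r_A$. We write $x\sim y$ if $x/y\in\Gamma$. For $\rho$ a power of two, let $D_\rho=\{t\in\Gamma\colon\rho\leq r(t)<2\rho\}$.

\begin{proposition}\label{p:six}
The number of solutions in $A$ of
\begin{equation}\label{e:six}
x_1x_2x_3=x_1'x_2'x_3',\qquad x_i\sim x_i'\quad(i=1,2,3),
\end{equation}
is $\lesssim|S|n^2L$.
\end{proposition}

\begin{proof}
Call $(x,y,z)\in A^3$ with $x\sim y$ a \emph{half}, and call $yz/x$ its \emph{value}. There are at most $n^2L$ halves. Let $N(w)$ count those of value $w$. Solutions of \eqref{e:six} correspond to pairs of halves $(x_1,x_1',x_3')$, $(x_2',x_2,x_3)$ with a common value $w$.

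Exactly $m(x,z)$ halves have the same value and the same middle entry as $(x,y,z)$. Fix $w$, and let $X_i$ be the set of middle entries for which this number lies in $[2^i,2^{i+1})$. The classes with $2^i|X_i|<N(w)/\ell^2$ account for a proportion $O(1/\ell)$ of the halves of value $w$. Apply Lemma~\ref{l:poor} to each pair of the other classes. It follows that all but a proportion $o(1)$ of the solutions satisfy
\begin{equation}\label{e:max}
N(x_1'x_3'/x_1)\,m(x_2,x_1')\lesssim|S|\max\big(m(x_1,x_3'),m(x_3,x_2')\big)\,.
\end{equation}
By symmetry, at least half of the solutions satisfy \eqref{e:max} under all six permutations of the indices. Given such a solution, permute the indices so that $m(x_2,x_1')$ is the largest of the numbers $m(x_i,x_j')$ with $i\neq j$. Then $N(x_1'x_3'/x_1)\lesssim|S|$. Only $\lesssim|S|n^2L$ solutions have this last property.
\end{proof}

A \emph{block} is a ratio $\lambda$ together with a nonempty set $X$ of one of two kinds:
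\[
X=A\cap\lambda^{-1}A\quad(\lambda\in\Gamma),\qquad\text{or}\qquad X=A\cap\lambda^{-1}A\cap c\Gamma\quad(\lambda,c\in F^*)\,.
\]
We denote a block by $X$, leaving $\lambda$ understood. Within either kind, a pair $(x,\lambda x)$ with $x\in X$ determines the block. For the second kind, $|X|=m(x,\lambda x)$. A \emph{family of level $\alpha$} is a set of blocks of one kind with $\alpha\leq|X|<2\alpha$.

By Lemma~\ref{l:poor} applied to the sets $A_t$ with $t\in D_\rho$, the sum of $m(x,y)$ over the pairs with $m(x,y)\lesssim|S|/\rho$ is at least $|D_\rho|\rho^2/2$. This is a sum of $|X|^2$ over blocks of the second kind. So for each nonempty $D_\rho$ there is a family $\D$ of some level $\alpha$ with
\begin{equation}\label{e:flip}
\alpha\lesssim|S|/\rho,\qquad |\D|\alpha^2\gtrsim|D_\rho|\rho^2\,.
\end{equation}

Call $(a,b)\in X\times A$ \emph{admissible} for the block $X$ if both $[a,b]$ and $[\lambda a,b]$ lie in $\Pi$. By Lemma~\ref{l:reg}(iii), at least half of the pairs are admissible. Let $\Pi_X$ be the set of their labelled products $[a,b]$. We claim that every family $\D$ of level $\alpha$ satisfies
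\begin{equation}\label{e:PiX}
\alpha\sum_{X\in\D}|\Pi_X|\lesssim\frac{|S|LP^2}{n^2}\,.
\end{equation}
Indeed, take $X\in\D$, $x\in X$ and $[a,b]\in\Pi_X$. There are $\gtrsim n^4/P^2$ ways to write $[a,b]=[a_1,b_1]$ and $[\lambda a,b]=[a_2,b_2]$. Each gives $a_1b_1(\lambda x)=a_2b_2x$ with $b_1\sim b_2$. For the first kind, $a_1\sim a_2$ and $\lambda x\sim x$. For the second, $a_1\sim x$ and $\lambda x\sim a_2$. In either case we obtain a solution of \eqref{e:six} which determines all the choices, so Proposition~\ref{p:six} gives \eqref{e:PiX}.

\begin{proposition}\label{p:moment}
For every $\rho$ we have $|D_\rho|^2\rho^5\lesssim|S|^3LP^2/n^2$.
\end{proposition}

\begin{proof}
Take $\D$ as in \eqref{e:flip}. There are $\gtrsim|\D|\alpha n$ triples $(X,a,b)$ with $(a,b)$ admissible for $X\in\D$. Map each to $(X,[a,b])$. If $(X,a,b)$ and $(X,ta,b/t)$ are two such triples, then $a,\lambda a,b/t\in A_t$. So there are at most $\sum_tr(t)^3\lesssim|S|n^2$ pairs of triples with the same image, by \eqref{e:third}. Cauchy--Schwarz and \eqref{e:PiX} give $|\D|^2\alpha^3\lesssim|S|^2LP^2/n^2$. Multiply by $\alpha$ and use \eqref{e:flip}.
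\end{proof}

\section{Proof of Theorem \ref{t:one}}\label{sec:one}
By \eqref{e:energy}, some $\rho$ has $|D_\rho|\rho^2\gtrsim n^4/P$. If $\rho\leq|S|^{1/2}$, take the blocks $A_t$ with $t\in D_\rho$. Otherwise use \eqref{e:flip}. In both cases we have a family $\D$ of level $\alpha$ with
\begin{equation}\label{e:family}
\alpha\lesssim|S|^{1/2},\qquad|\D|\alpha^2\gtrsim n^4/P\,.
\end{equation}

For $X\in\D$, let $S_X$ be the set of $z\in X+X$ such that $\lambda z$ is $\alpha$-poor. By Lemma~\ref{l:poor} applied to $\lambda X$, all but $6\theta|X|^2$ pairs from $X$ have their sum in $S_X$. In particular $|S_X|\gg\alpha$.

For blocks of the first kind, $(z,\lambda z)$ determines $(X,z)$, and $\lambda z$ is a poor element of $z\Gamma$. Hence $\sum_X|S_X|\lesssim|S|^2/\alpha$. For the second kind, the same count applies once we fix the cosets containing $X$ and $\lambda X$, since these and $z$ determine the coset of $\lambda z$. So then $\sum_X|S_X|\lesssim\Delta^2|S|^2/\alpha$. Let $\Delta_X$ be the number of cosets meeting $X$, which is at most $\Delta$ for the first kind and is $1$ for the second.

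By these bounds, \eqref{e:PiX}, \eqref{e:family} and Markov's inequality, we may discard at most half of $\D$ so that every remaining block satisfies
\begin{equation}\label{e:typical}
\Delta_X|S_X|^2\lesssim\frac{\Delta^4\alpha^2|S|^4P^2}{n^8},\qquad|\Pi_X|\leq\frac{\alpha|A|}{4T},\qquad\text{where}\quad T\gtrsim\frac{n^7}{|S|LP^3}\,.
\end{equation}

Group the admissible pairs for $X$ into classes by labelled product, and retain the classes with at least $T$ members. At least $\alpha|A|/4$ pairs are retained. For $a\in X$ and $t\in\Gamma$, put
\[
\omega_X(a,t)=\sum_b\frac1{|\text{class of }(a,b)|}\,,
\]
the sum being over those $b$ for which $(a,b)$ and $(ta,b/t)$ are both retained. Then
\begin{equation}\label{e:weights}
\omega_X(a,t)=\omega_X(ta,1/t)\leq\frac{r(t)}T,\qquad\sum_t\omega_X(a,t)\leq|A|,\qquad\sum_{a,t}\omega_X(a,t)\geq\frac{\alpha|A|}4\,.
\end{equation}
Choose a new $\rho$ such that the elements $t\in D_\rho$ carry weight $\gg|\D|\alpha|A|/\ell$, summed over all $X$ and $a$. We bound this weight in two ways.

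First, if $\omega_X(a,t)>0$, then $a$ and $\lambda a$ lie in $A_t$, and they determine $X$. Hence
\begin{equation}\label{e:first}
|\D|\alpha nT\lesssim|D_\rho|\rho^3\,.
\end{equation}

Second, we show that some $X\in\D$ satisfies
\begin{equation}\label{e:second}
(\alpha nT)^2\lesssim|D_\rho|\rho^2\Delta_X|S_X|^2\,.
\end{equation}
By dyadic pigeonholing there are $X$ and $\Lambda\subseteq D_\rho$ such that the sums $\sum_a\omega_X(a,t)$, for $t\in\Lambda$, agree up to a factor $2$ and have total $\Omega\gg\alpha|A|/\ell^2$. If $|\Lambda|\leq100$, then $\Omega\ll\alpha\rho/T\ll|S_X|\rho/T$, and \eqref{e:second} follows.

Otherwise apply Theorem~\ref{t:cosets} to $\Lambda$. Give the quadruple $(a,t,a',t')$, with $t,t'\in\Lambda$, the weight $\omega_X(a,t)\omega_X(a',t')$, and form the vector sum
\[
(z_1,z_2)=(a,ta)+(a',t'a')\,.
\]
The total weight is $\Omega^2$. By \eqref{e:weights}, the quadruples with $z_1\notin S_X$ or $z_2\notin S_X$ have weight $O(\theta\alpha^2|A|^2)=o(\Omega^2)$. Those with $t=t'$ have weight at most $\Omega^2/50$, and those for which the edge $tt'$ is deleted have weight at most $8\theta\Omega^2$. Each quadruple has weight at most $4\rho^2/T^2$, so $\gg\Omega^2T^2/\rho^2$ quadruples remain. In half of them the edge is oriented away from $t'$. Now
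\[
z_2-t'z_1=a(t-t')\,.
\]
Thus $z_1,z_2,t'$ and the coset of $a$ determine the colour of $tt'$. This leaves at most $k$ choices for $t$, after which $a$ and $a'$ are determined. So $\Omega^2T^2/\rho^2\ll k|S_X|^2|\Lambda|\Delta_X$, which proves \eqref{e:second}.

Multiply \eqref{e:first} by \eqref{e:second}, and apply Proposition~\ref{p:moment} and \eqref{e:typical}. This gives
\[
|\D|\alpha\,n^3T^3\lesssim\frac{|S|^3LP^2}{n^2}\cdot\frac{\Delta^4|S|^4P^2}{n^8}\,.
\]
By \eqref{e:family} and \eqref{e:typical}, the left side is $\gtrsim n^{28}|S|^{-7/2}P^{-10}L^{-3}$. Hence $n^{38}\lesssim|S|^{21/2}P^{14}(\Delta L)^4$. Since $\Delta L\lesssim n$, we conclude that $n^{68}\lesssim|S|^{21}P^{28}$. \hfill$\Box$

\medskip
By \eqref{e:energy}, the mean of $m(x,y)$ over $A\times A$ is $\gtrsim n^2/P$. By Lemma~\ref{l:poor}, its typical value is $\lesssim|S|/n$. If the two were comparable, we would have $|S|P\gtrsim n^3$. However, the mean may come from a polynomially sparse set of pairs, which Theorem~\ref{t:cosets} is allowed to delete. The losses in the proof come from working around this possibility.

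\section{Proof of Theorem \ref{t:cosets}}\label{sec:cosets}
A \emph{fibre} at a vertex $x$ of a coloured graph is the set of neighbours of $x$ in one colour, provided it is nonempty. While some fibre has at most $k$ elements, orient its edges away from $x$ and set them aside. It suffices to show that at most $\theta|X|^2$ edges are left. Suppose not. We then have a graph on $X$ with more than $\theta|X|^2$ edges, all of whose fibres have more than $k$ elements. Put
\[
\tau=\ell^{-0.89},\qquad\gamma=\ell^{-0.85},\qquad b=\ell^{-100}\,.
\]

\subsubsection*{Step 1: cells}
Let $dv$ give weight $[F_v:\Q_p]/[F:\Q]$ to a finite place $v$ above $p$, and weight $1/[F:\Q]$ to each embedding $F\to\C$. We call the embeddings infinite places. With absolute values extending the usual ones on $\Q$, the product formula and the Weil height read
\[
\int\log|g|_v\,dv=0,\qquad h(g)=\int\log^+|g|_v\,dv=\frac12\int\big|\log|g|_v\big|\,dv\qquad(g\in F^*)\,.
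\]
The functions $v\mapsto\log|g|_v$, for $g\in\Gamma$, span a subspace of $L^1(dv)$ of dimension at most $\ell^{1.1}$. Let $w$ be twice the sum of the absolute values of an Auerbach basis of this subspace, increased by $1$ at the infinite places. Then
\begin{equation}\label{e:w}
\big|\log|g|_v\big|\leq w(v)h(g)\quad(g\in\Gamma),\qquad\int w\,dv\leq3\ell^{1.1}\,.
\end{equation}

At a finite place, put $d_v(x,y)=-\log|x-y|_v$. At an infinite place, take a random system of nested square grids in $\C$, as in \cite{Pinned}. Start with a grid of side $2^u$, where $u\in[0,1)$, the direction and the translation are all uniformly random. Subdivide it repeatedly. Also coarsen it repeatedly, each time choosing uniformly among the four ways to do so. Let $d_v(x,y)$ be minus the logarithm of the side of the smallest square containing the images of $x$ and $y$.

The law of the grid system is invariant under similarities. So the law of $\xi=d_v(x,y)+\log|x-y|_v$ is the same for all pairs $x\neq y$. We have $\xi\leq\log\sqrt2$. Also $\Pb(\xi<-s)\ll e^{-s}$, because a grid of side $l$ separates the two points with probability $O(|x-y|_v/l)$. At finite places put $\xi=0$. From now on, integration in $v$ includes expectation over the grids. By the product formula,
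\begin{equation}\label{e:pf}
\int d_v(x,y)\,dv\quad\text{is the same for all }x\neq y\,.
\end{equation}

For each $v$ and $t\in\R$, the relation $d_v(x,y)\geq t$ is an equivalence relation on $X$. Call its classes \emph{cells}. Write $\int\cdots dC$ for summation over cells followed by integration in $t$ and $v$. For $g=(x-y)/(x-y')$, Jensen's inequality and the tail bound on $\xi$ give
\begin{equation}\label{e:height}
h(g)\leq\int1_{x,y\in C,\;y'\notin C}\,dC=\int\big(d_v(x,y)-d_v(x,y')\big)_+\,dv\leq h(g)+O(1)\,.
\end{equation}

\subsubsection*{Step 2: a regular subgraph}
Let $e(Y)$ count the ordered edges inside $Y$. Choose a nonempty $Y\subseteq X$ maximising $e(Y)/|Y|^{2-\tau}$, and put $\vartheta=e(Y)/|Y|^2$. Comparison with $X$ gives $\vartheta\geq\theta$ and $|Y|\geq\theta^{1/\tau}|X|\geq k^{-1/4}|X|\geq k^{3/4}$. Comparison with $Y$ minus a vertex shows that all degrees in $Y$ are at least $(1-\tau)\vartheta|Y|$.

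We now delete edges and vertices from the graph on $Y$. At any stage, call a cell \emph{small} if it contains fewer than $b|Y|$ surviving vertices, and \emph{large} otherwise. Let $B(x,y)$ be the set of places, with their grids, at which the smallest cell containing $x$ and $y$ is small. Apply the following rules while possible.
\begin{enumerate}
\item Delete the edges of a fibre with fewer than $k^{1/2}$ elements.
\item Delete an edge $xy$ with $\int_{B(x,y)}w\,dv>\theta$.
\item Delete a vertex of degree less than $(1-\gamma)\vartheta|Y|$.
\end{enumerate}
There are at most $|Y||X|/k$ fibres, so rule 1 deletes at most $k^{-1/4}|Y|^2$ edges.

For rule 2, order the vertices by time of deletion, with the survivors last. Fix $v$, its grid, and $x$. Consider the later vertices $y$ such that rule 2 deletes $xy$ at a time when $v\in B(x,y)$. The corresponding cells all contain $x$, so they are nested. At the time when the edge with the largest cell was deleted, that cell was small and all these $y$ survived in it. So there are at most $b|Y|$ of them. Summing over $x$ and integrating against $w$, we see that rule 2 deletes at most $3\ell^{1.1}b|Y|^2/\theta\leq\ell^{-88}|Y|^2$ edges.

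A vertex deleted by rule 3 has lost at least $\gamma\vartheta|Y|/2$ edges. Until $\gamma\vartheta|Y|/4$ vertices have gone, at least $\gamma\vartheta|Y|/4$ of these edges were lost through rules 1 and 2. That can happen to only $O(\ell^{-77}|Y|)$ vertices, so the number $\gamma\vartheta|Y|/4$ is never reached. Thus the final graph has at least $(1-\gamma)|Y|$ vertices and at least $(1-\gamma)^2\vartheta|Y|^2$ ordered edges. We work in this graph from now on.

Let $(x,y)$ be a uniformly random ordered edge. For a set $C$ of vertices write
\[
p=\Pb(x\in C),\qquad q=1-p,\qquad a=\Pb(x,y\in C)\,.
\]
Then $(1-\gamma)|C|/|Y|\leq p\leq2|C|/(\theta|Y|)$, and the choice of $Y$ gives $a\leq(1+O(\gamma))p^{2-\tau}$. We deduce that
\begin{equation}\label{e:mix}
a-p^2\leq O(\gamma)\,p^2q\qquad\text{for every large cell.}
\end{equation}
For $p\leq1/2$ this holds because $(b/2)^{-\tau}\leq1+\gamma$. For $p>1/2$, apply the bound on $a$ to the complement: $a-p^2=\Pb(x,y\notin C)-q^2\leq(1+O(\gamma))q^{2-\tau}-q^2\ll\gamma q$.

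Finally, let $xy$ be any edge and suppose that $g=(x-y)/(x-y')\in\Gamma$. Since rule 2 no longer applies, \eqref{e:w} and Cauchy--Schwarz for the terms $\xi$ give
\begin{equation}\label{e:small}
\int_{\rm small}1_{x,y\in C,\;y'\notin C}\,dC\leq\int_{B(x,y)}|d_v(x,y)-d_v(x,y')|\,dv\leq\theta h(g)+O(\sqrt\theta)\,.
\end{equation}

\subsubsection*{Step 3: equidistribution}
A \emph{subdivision} is a partition of every fibre into parts with at least $k^{1/8}$ elements. Given a subdivision and the random edge $(x,y)$, let $\mu$ be the uniform measure on the part containing $y$ in its fibre at $x$. Draw $y'$ from $\mu$, and put $g=(x-y)/(x-y')\in\Gamma$. Given $x$ and $\mu$, the points $y,y'$ are independent with law $\mu$. In particular $\Ex\mu(C)=p$. Define
\[
V(C)=\Ex(\mu(C)-p)^2,\qquad U(C)=\Pb(x,y\in C,\ y'\notin C),\qquad\bar h=\Ex h(g),
\]
\[
W=\int_{\rm large}p^2q\,dC,\qquad G=\int_{\rm large}\big(V+|a-p^2|\big)\,dC\,.
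\]
The quantity $W$ is finite, since singletons are small, and it does not depend on the subdivision.

\begin{lemma}\label{l:equi}
Every subdivision satisfies $G\ll\gamma W$ and $1\ll W\ll\bar h\ll W$.
\end{lemma}

\begin{proof}
By \eqref{e:height} and \eqref{e:small},
\begin{equation}\label{e:U}
\bar h\leq\int U\,dC\leq\bar h+O(1),\qquad\int_{\rm small}U\,dC\leq\theta\bar h+O(\sqrt\theta)\,.
\end{equation}
On large cells $U\leq\min(a,q)\ll p^2q$ by \eqref{e:mix}. Hence $\bar h\ll W+\sqrt\theta$.

Let $y^*$ be uniform among the elements other than $y$ in the part containing $y$. By \eqref{e:pf},
\[
\int\big(\Pb(y,y^*\in C)-a\big)\,dC=0\,.
\]
The integrand is always at least $-2U$. On a large cell it is at least
\[
p^2+V-2k^{-1/8}pq-a\geq V+|a-p^2|-O(\gamma)p^2q\,,
\]
by \eqref{e:mix} and $p\geq b/2$. It follows that $G\ll\gamma W+\sqrt\theta$.

Computing $\Ex[1_{x\in C}(1_{y\in C}-p)^2]$ in two ways gives
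\[
p^2q+(a-p^2)(q-p)=U+\Ex\big[1_{x\in C}(\mu(C)-p)^2\big]\,.
\]
Hence $W\leq\bar h+O(1)+G$. So $W\ll\bar h+1$ and $G\ll\gamma(\bar h+1)$. It remains to show that $\bar h\gg1$.

Fix an infinite place $v$. Choose $s$ so that every disc of radius $s$ has $p\leq1/2$, while some disc of radius $2s$ has $p>1/2$. Among the grid squares with side in $(2^{-8}s,2^{-7}s]$, let $C$ have the largest $p$, so that $p(C)\gg1$. Let $C^+\supset C$ be its ancestor seven generations up, so that $p(C^+)\leq1/2$. Both are large cells, and each occurs for an interval of $t$ of length at least $\log2$.

Given the grid containing $C$, the position of $C$ in $C^+$ is uniform. If $x,y\in C$ and $|g|_v\geq1/2$, then $y'$ is within three squares of $C$, so it lies in $C^+$ with probability at least $9/10$. Taking expectations over the grids,
\[
\tfrac9{10}\Ex a(C)-\Pb(|g|_v<1/2)\leq\Ex\big[1_{x,y\in C}\,\mu(C^+)\big]\leq\tfrac12\Ex a(C)+\Ex\sqrt{V(C^+)}\,.
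\]
Use $a\geq p^2-|a-p^2|$ and average over the infinite places. This gives $1\ll\bar h+G+\sqrt G$, and therefore $\bar h\gg1$.
\end{proof}

\subsubsection*{Step 4: parts of controlled diameter}
On a fibre at $x$, regard $h((x-y)/(x-y'))$ as the distance between $y$ and $y'$. Choose $y_0$ in the fibre with least mean distance to the fibre, and let $r(y)$ be the distance from $y$ to $y_0$. Lemma~\ref{l:equi}, for the subdivision into whole fibres, gives $\Ex r(y)\ll W$.

Order each fibre by $r$, and cut it into consecutive \emph{shells} with between $\lceil k^{1/4}\rceil$ and $2\lceil k^{1/4}\rceil$ elements. Call the last shell \emph{outer} and the others \emph{inner}. Let $Q$ be the shell containing $y$, let $R$ be its diameter, and let $M$ be the mean distance between two independent points of $Q$. We claim that
\begin{equation}\label{e:shells}
\Ex[R\,1_{\rm inner}]\ll W,\qquad\Ex[M\,1_{\rm inner}]\gg W\,.
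\end{equation}
The diameter of an inner shell is at most twice the least value of $r$ on the next shell. This gives the first bound. Lemma~\ref{l:equi}, for the subdivision into shells, gives $\Ex M\gg W$. So for the second bound it suffices to show that $\Ex[r(y)1_{\rm outer}]=o(W)$.

Put $\delta=k^{-1/10}$, and let $\mu_0$ be the uniform measure on the whole fibre. The outer shell has measure at most $\delta^2$. By \eqref{e:height}, $r(y)\leq\int1_{x,y\in C,\,y_0\notin C}\,dC$. We split the cells into three classes and bound their contributions to $\Ex[r(y)1_{\rm outer}]$.
\begin{itemize}
\item Small cells contribute $O(\theta W+\sqrt\theta)$, by \eqref{e:small}.
\item Large cells with $\mu_0(C)\geq\delta$ contribute at most
$\delta\,\Ex\int\mu_0(C)1_{x\in C,\,y_0\notin C}\,dC\ll\delta W$, by \eqref{e:height}.
\item Large cells with $\mu_0(C)<\delta$ contribute at most $\delta\int_{\rm large}\Pb(\mu_0(C)<\delta)\,dC\ll\delta b^{-2}\gamma W$, by Chebyshev's inequality and Lemma~\ref{l:equi}.
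\end{itemize}
All three are $o(W)$, which proves \eqref{e:shells}.

\subsubsection*{Step 5: splitting the shells}
Fix an inner shell $Q$ at $x$, with its uniform measure $\mu_Q$. Modulo constants, the functions $f_v(y)=-\log|x-y|_v$ on $Q$ span a space of dimension at most $\ell^{1.1}$, since they come from homomorphisms $\Gamma\to\R$. Take an orthonormal basis of this space consisting of functions of mean zero. Divide it into $N=\lceil\ell^{0.25}\rceil$ batches, possibly empty, of at most $\lceil\ell^{0.85}\rceil$ functions each.

For the $j$th batch, partition $Q$ by rounding $\operatorname{sgn}(\phi)\log(1+|\phi|)$ to a multiple of $\ell^{-10}$, for each $\phi$ in the batch. Since $|\phi|\leq|Q|^{1/2}$, each function gives at most $\ell^{11}$ values, and there are at most $k^{1/100}$ classes. Every unit vector in the span of the batch is within $O(\ell^{-9})$, in $L^2(\mu_Q)$, of a function which is constant on classes. The classes with fewer than $k^{1/8}$ elements have total measure at most $k^{-1/10}$. Merge them into one of the other classes.

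Let $\Ex_j$ denote conditional expectation with respect to the resulting partition. Suppose that $\psi\colon Q\to[0,\Theta]$. By the last paragraph, $\Var(\Ex_j\psi)$ is at least the squared norm of the projection of $\psi$ onto the span of the $j$th batch, minus $O(\ell^{-9}\Theta^2)$. Writing $\sigma_v^2=\Var f_v$ and summing over $j$, we get
\begin{equation}\label{e:explain}
\frac1N\sum_j\Var(\Ex_j\psi)\geq\frac{\Cov(\psi,f_v)^2}{N\sigma_v^2}-O(\ell^{-9}\Theta^2)\qquad\text{if }\sigma_v>0\,.
\end{equation}
Define
\[
J_v=\frac1N\sum_j\int_\R\Var\big(\Ex_j1_{d_v(x,\cdot)\geq t}\big)\,dt\,,
\]
averaged over the grids if $v$ is infinite, and put $J(Q)=\int J_v\,dv$.

We first bound $J$ from above. Using the $j$th partition in every inner shell, and leaving the outer shells whole, gives a subdivision, with measures $\mu_j$ say. Then $\Ex[J(Q)1_{\rm inner}]$ is the mean over $j$ of $\int\Ex[1_{x\in C}(\mu_j(C)-\mu_Q(C))^2]\,dC$. On large cells, the integrand is at most $V(C)$ for the $j$th subdivision. On small cells, it is at most $U(C)$ for the subdivision into shells. So Lemma~\ref{l:equi} and \eqref{e:U} give
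\begin{equation}\label{e:Jupper}
\Ex[J(Q)1_{\rm inner}]\ll\gamma W\,.
\end{equation}

For the lower bound, let $m_v$ be a median of $f_v$ on $Q$, let $M_v$ be the mean of $|f_v-m_v|$, and let $R_v=w(v)R$. Then $|f_v-m_v|\leq R_v$ on $Q$, and $M\leq\int M_v\,dv\leq2M$. Put $c_v=0$ at finite places. At infinite places let $c_v$ be an absolute constant with $\Pb(|\xi|\leq c_v)\geq1/2$.

Suppose that $\sigma_v>0$, and let $0<T\leq R_v$. Apply \eqref{e:explain} to
\[
\psi(y)=\int_I1_{d_v(x,y)\geq t}\,dt,\qquad I=[m_v-T-c_v,\;m_v+T+c_v]\,,
\]
and average over the grids. By Cauchy--Schwarz the left side is at most $|I|J_v$. The grid average of $\psi$ is a nondecreasing function of $f_v$, with slope at least $1/2$ on $[m_v-T,m_v+T]$. Let $f_v^T$ be $f_v$ truncated to that interval. By Jensen's inequality,
\[
J_v+O(\ell^{-9})(R_v+c_v)\gg\frac{\Cov(f_v^T,f_v)^2}{N\sigma_v^2(T+c_v)}\,.
\]
For $T=R_v$ the covariance is $\sigma_v^2$. For $T=M_v$ it is at least
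\[
\tfrac14\Ex\big[|f_v-m_v|\min(|f_v-m_v|,M_v)\big]\geq M_v^2/16\,,
\]
as one sees by comparing with an independent point on the other side of the median. The geometric mean of the two resulting bounds is
\[
J_v+O(\ell^{-9})(R_v+c_v)\gg\frac{M_v^2}{N\sqrt{(M_v+c_v)(R_v+c_v)}}\,.
\]
Places with $\sigma_v=0$ have $M_v=0$ and can be ignored. Integrate in $v$, using Cauchy--Schwarz, \eqref{e:w} and $M\leq R$. Since $N\ell^{0.55}\ll\ell^{0.8}$, we obtain
\[
J(Q)+O(\ell^{-7})(R+1)\gg\ell^{-0.8}\frac{M^2}{R+1}\,.
\]
Average over the inner shells. By Cauchy--Schwarz, \eqref{e:shells} and $W\gg1$, this gives $\Ex[J(Q)1_{\rm inner}]\gg\ell^{-0.8}W$. As $\gamma=\ell^{-0.85}$, this contradicts \eqref{e:Jupper} for large $\ell$. \hfill$\Box$

\section{Proof of Theorem \ref{t:two}}\label{sec:two}
We return to the notation of Section~\ref{sec:prelim}. By dyadic pigeonholing in \eqref{e:energy}, there is a set
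\[
D=\{d\in\Gamma\colon\alpha\leq r_A(d)<2\alpha,\ \beta\leq r_B(d)<2\beta\}
\]
with $|D|\alpha\beta\gtrsim E$. By symmetry we may assume that $\alpha\geq\beta$. Then \eqref{e:third} gives $\beta\lesssim|S|n^2/E$.

The group $\Gamma$ acts freely on labelled products by $d[a,b]=[da,b]$. We estimate the size of
\[
\mathcal E=\{(s,d)\in\Pi\times D\colon ds\in\Pi\}
\]
from both sides, using two propositions.

\begin{proposition}\label{p:edges}
We have $|\mathcal E|^2\alpha\beta\lesssim|S|nP^3$.
\end{proposition}

\begin{proposition}\label{p:st}
Let $X,Y,Z\subset\C$ be nonempty sets of size at most $n^2$, with $0\notin X$. Suppose that each $x\in X$ has $x+y\in Z$ for at least half of all $y\in Y$. Then
\[
\sum_{\lambda\in\C^*}|X\cap\lambda^{-1}X|^2\lesssim\frac{|Z|^{8/3}}{|Y|^{2/3}}+\frac{|Z|^2|X|}{|Y|}\,.
\]
\end{proposition}

We deduce the theorem first. For $d\in D$, let $Z_d$ be the set of $\beta$-poor elements of $A_d+B_d$. If $z\in Z_d$, then $dz\in S\cap z\Gamma$. Hence $\sum_d|Z_d|\lesssim|S|^2/\beta$. Put $K=|S|^2/E$. Then $|Z_d|\lesssim K\alpha$ for all $d$ in a set $D'$ containing at least half of $D$.

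Let $X_d$ consist of the $x\in A_d$ with $x+y\in Z_d$ for at least half of all $y\in B_d$. By Lemma~\ref{l:poor}, $|X_d|\geq\alpha/2$. In particular $|Z_d|\gg\alpha$, so $K\gtrsim1$. Proposition~\ref{p:st} now gives
\begin{equation}\label{e:Xd}
\sum_{t\in\Gamma}r_{X_d}(t)^2\lesssim K^{8/3}\alpha^3/\beta\qquad(d\in D')\,.
\end{equation}

By Lemma~\ref{l:reg}(iii), there are $\gtrsim|D|\alpha n$ triples $(d,a,b)$ with $d\in D'$, $a\in X_d$, $b\in B$ and $([a,b],d)\in\mathcal E$. Cauchy--Schwarz gives
\begin{equation}\label{e:cs}
(|D|\alpha n)^2\lesssim|\mathcal E|\sum_{d\in D'}\sum_{t\in\Gamma}r_{X_d}(t)r_B(t)\,.
\end{equation}
We have $\sum_dr_{X_d}(t)\leq r_A(t)^2$. So by \eqref{e:third}, the terms with $r_A(t)\leq r_B(t)$ contribute $\lesssim|S|n^2$ to the double sum. Over the other $t$ we have $\sum r_B(t)^2\leq E$, so by \eqref{e:Xd} they contribute $\lesssim|D|K^{4/3}(\alpha^3E/\beta)^{1/2}$.

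Suppose that the first bound is the larger. Then \eqref{e:cs}, Proposition~\ref{p:edges} and $\alpha\geq\beta$ give $E^2\lesssim\beta|S|(|S|nP^3)^{1/2}$. Inserting $\beta\lesssim|S|n^2/E$ and \eqref{e:energy}, we get
\[
n^{19}\lesssim|S|^5P^9\,.
\]
If the second bound is the larger, the same estimates give $En^2\lesssim K^{4/3}E^{1/2}(|S|nP^3)^{1/2}$. That is, $E^{11}n^9\lesssim|S|^{19}P^9$, and so
\[
n^{53}\lesssim|S|^{19}P^{20}\,.
\]
Since $53/39>19/14$, in both cases $\max(|S|,P)\gtrsim n^{19/14}$. It remains to prove the propositions.

\begin{proof}[Proof of Proposition \ref{p:edges}]
Choose $(s,d)$ uniformly from $\mathcal E$, and let $d'$ be a conditionally independent copy of $d$ given $s$. Choose $a\in A_d$ and $b\in B_{d'}$ uniformly. Then $a$ and $b$ are independent given $s$.

Given $s$, split the values of $a$ into $O(\ell)$ classes on which the conditional probability varies by at most a factor $2$, and one class on which it is below $n^{-2}$. Do the same for $b$. Let $X$ and $Y$ be the classes containing $a$ and $b$. By Lemma~\ref{l:poor}, with probability $1-O(\theta)$,
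\[
m(a,b)\lesssim\frac{|S|}{\min(|X|,|Y|)}\leq\frac{|S|n}{|X||Y|}\,.
\]
Also $\En(a\mid s)\leq\Ex\log|X|+O(\log\ell)$, and similarly for $b$. Since $1\leq m(a,b)\leq n$, it follows that
\begin{equation}\label{e:ent}
\En(a\mid s)+\En(b\mid s)+\Ex\log m(a,b)\leq\log(|S|n)+o(\ell)\,.
\end{equation}

Let $w$ and $w'$ be the orbits of $(s,a)$ and $(s,b)$ under the diagonal action of $\Gamma$. Since $D=D^{-1}$, the pairs $(s,a)$ and $(ds,da)$ have the same law. Each of them determines $w$, and together they determine $d$. By submodularity,
\[
\En(w)\leq2\En(s,a)-\En(s,d,a)\leq2\En(s,a)-\log(|\mathcal E|\alpha)\,.
\]
Likewise $\En(w')\leq2\En(s,b)-\log(|\mathcal E|\beta)$. Given $w$ and $w'$, the triple $(s,a,b)$ lies in a single orbit, so it has at most $m(a,b)$ possible values. Therefore
\[
\Ex\log m(a,b)\geq\En(s,a,b)-\En(w)-\En(w')\geq\log(|\mathcal E|^2\alpha\beta)-3\En(s)-\En(a\mid s)-\En(b\mid s)\,.
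\]
Combine this with \eqref{e:ent} and $\En(s)\leq\log|\Pi|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:st}]
We use the complex Szemer\'edi--Trotter theorem \cite{Toth,Zahl} in the following form: for finite $U\subset\C$ and $j\geq2$, at most $O(|U|^4/j^3)$ lines contain $j$ or more points of $U\times U$.

The hypothesis implies $|Z|\geq\max(|X|,|Y|)/2$. Let $\Lambda$ be the set of $\lambda$ with $\tau\leq|X\cap\lambda^{-1}X|<2\tau$. It suffices to bound $|\Lambda|\tau^2$. As $|\Lambda|\tau\leq|X|^2$, we may assume that $\tau\geq16$.

For $\lambda\in\Lambda$ there are at least $\tau|Y|^2/4$ triples $(x,y,y')$ with $x\in X\cap\lambda^{-1}X$ and $(x+y,\lambda x+y')\in Z\times Z$. So at least $|Y|^2/16$ points of $Y\times Y$ lie on a line of slope $\lambda$ containing at least $\tau/8$ points of $Z\times Z$. By dyadic pigeonholing, for some power of two $\sigma$ there are $\gtrsim|\Lambda||Y|^2/\sigma$ such lines, each containing at least $\sigma$ points of $Y\times Y$. The incidence theorem in $Z\times Z$ gives
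\[
|\Lambda|\tau^3\lesssim\sigma|Z|^4/|Y|^2\,.
\]
If $\sigma=1$, multiply this by $|\Lambda|\tau\leq|X|^2$ to get $|\Lambda|\tau^2\lesssim|Z|^2|X|/|Y|$. If $\sigma\geq2$, the incidence theorem in $Y\times Y$ gives $\sigma\lesssim|Y||\Lambda|^{-1/2}$, and hence $(|\Lambda|\tau^2)^{3/2}\lesssim|Z|^4/|Y|$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bloom} T. F. Bloom, \emph{Control and its applications in additive combinatorics}, arXiv:2501.09470.
\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.
\bibitem{CZ} A. Cohen and D. Zakharov, \emph{Moderate-doubling sets in $\mathbb F_2^n$ intersect subspaces}, arXiv:2512.19884.
\bibitem{Cushman} A. Cushman, \emph{A note on the sum-product problem and the convex sumset problem}, arXiv:2512.13849.
\bibitem{CDW} A. Cushman, C. Demeter and S. Wu, \emph{Near optimal three-fold additive energy bound for points on convex curves}, arXiv:2608.12316.
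\bibitem{Dot} \emph{Distinct dot products and the multiplicative rank of directions}, arXiv:2612.19107.
\bibitem{Elekes} G. Elekes, \emph{On the number of sums and products}, Acta Arith. 81 (1997), 365--367.
\bibitem{ES} P. Erd\H os and E. Szemer\'edi, \emph{On sums and products of integers}, Studies in Pure Mathematics, Birkh\"auser, 1983, 213--218.
\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, arXiv:2311.05762.
\bibitem{GMT} B. Green, F. Manners and T. Tao, \emph{Sumsets and entropy revisited}, arXiv:2306.13403.
\bibitem{JS} X. Jia and J. Shen, \emph{Bounds for the real sum-product exponent}, arXiv:2612.49722.
\bibitem{KK} N. H. Katz and P. Koester, \emph{On additive doubling and energy}, SIAM J. Discrete Math. 24 (2010), 1684--1693.
\bibitem{KS} S. V. Konyagin and I. D. Shkredov, \emph{On sum sets of sets having small product set}, Proc. Steklov Inst. Math. 290 (2015), 288--299.
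\bibitem{Mumford} D. Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. 87 (1965), 1007--1016.
\bibitem{Pinned} OpenAI, \emph{The weak pinned planar distance theorem}, preprint, 2026, \texttt{github.com/openai/math}.
\bibitem{RS} M. Rudnev and S. Stevens, \emph{An update on the sum-product problem}, Math. Proc. Cambridge Philos. Soc. 173 (2022), 411--430.
\bibitem{SS} T. Schoen and I. D. Shkredov, \emph{On sumsets of convex sets}, Combin. Probab. Comput. 20 (2011), 793--798.
\bibitem{Shakan} G. Shakan, \emph{On higher energy decompositions and the sum-product phenomenon}, arXiv:1803.04637.
\bibitem{Solymosi} J. Solymosi, \emph{Bounding multiplicative energy by the sumset}, Adv. Math. 222 (2009), 402--408.
\bibitem{Toth} C. D. T\'oth, \emph{The Szemer\'edi--Trotter theorem in the complex plane}, Combinatorica 35 (2015), 95--126.
\bibitem{Zahl} J. Zahl, \emph{A Szemer\'edi--Trotter type theorem in $\R^4$}, Discrete Comput. Geom. 54 (2015), 513--572.
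\bibitem{ZWZ} K. Zhang, Y. Wang and Y. Zeng, \emph{A refined sum-product estimate via higher energies}, arXiv:2609.25711.
\end{thebibliography}

\end{document}
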